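\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{asp}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\para}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Stationary Large Deviations of Boundary-Driven\\ Asymmetric Exclusion in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
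This paper treats the asymmetric simple exclusion process on a $d$-dimensional cylinder placed between two reservoirs. For $d=1$, Derrida, Lebowitz, and Speer computed the large deviations functional of the stationary density from the matrix product form of the invariant measure. No such form is known for $d\ge2$. We establish the full large deviations principle in every dimension, throughout the interior of the maximal current phase. The rate function is the integral of the one-dimensional functional over the lines parallel to the drift. The proof uses neither integrability nor a dynamical large deviations principle. It combines time reversal, compactness of the logarithms of the stationary weights, and an identification of their limit points by rarefaction waves of the Burgers equation.
\end{abstract}

\section{Introduction}\label{sec:int}

Stationary states of particle systems that carry a current have been studied intensively over the past twenty-five years. For example, the large deviations of the density in the open symmetric exclusion process were computed by Derrida et al.\ \cite{DLS02}, the weakly asymmetric case was treated by Enaud and Derrida \cite{ED04}, and a general theory for diffusive systems was developed by Bertini et al.\ \cite{MFT}. A common finding is that the rate function is nonlocal. Much less is known when the drive is strong and the space has more than one dimension.

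We consider the basic model of this kind. Let $\Lambda_N=\{1,\dots,N\}\times(\Z/N\Z)^{d-1}$. Each site holds at most one particle. Whenever this constraint allows it, the following moves occur:
\begin{equation}\label{eq:model}
\begin{cases}
z\to z+e_1\text{ at rate }p,\quad z\to z-e_1\text{ at rate }q,\quad z\to z\pm e_k\ (k\ge2)\text{ at rate }\gamma,\\
\text{on }\{z_1=1\}:\ \text{creation at rate }p\rho_-,\quad\text{removal at rate }q(1-\rho_-),\\
\text{on }\{z_1=N\}:\ \text{creation at rate }q\rho_+,\quad\text{removal at rate }p(1-\rho_+).
\end{cases}
\end{equation}
The jumps in the first line stay within $\Lambda_N$, and $p>q$. The numbers $\rho_-$ and $\rho_+$ are the densities of the left and right reservoirs, as in Liggett \cite{Lig75}. Denote by $\mu_N$ the invariant law.

Our main result is the large deviations principle (LDP) for the density profile under $\mu_N$, at speed $N^d$, when $\rho_+<1/2<\rho_-$. This is the maximal current phase. The rate function is explicit, and it does not depend on $p$, $q$, or $\gamma$.

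Such a rate function plays the role of the free energy for a system out of equilibrium. In dimension one, it was found by Derrida, Lebowitz, and Speer \cite{DLS03} from the matrix ansatz of \cite{DEHP}. Further derivations and rigorous versions, all based on exact formulas for $\mu_N$, are given in \cite{BZ24,GI26,HY24}. The transverse jumps in \eqref{eq:model} destroy these formulas. They are not a small perturbation, since a particle changes its line about $N$ times while it crosses the system. It is therefore natural to ask whether an LDP holds for $d\ge2$, and what becomes of the nonlocal functional.

There is also a dynamical approach to the question. It starts from the action proposed by Jensen and Varadhan \cite{Var04} and the boundary costs proposed by Bodineau and Derrida \cite{BD06}. Bahadoran \cite{Bah10} computed the resulting quasi-potential on an interval and recovered the functional of \cite{DLS03}; see \cite{BDGJL11} for the viscous problem. These are results on macroscopic variational problems. The dynamical LDP of Quastel and Tsai \cite{QT} concerns the totally asymmetric process on $\Z$ and relies on its integrability. For symmetric exclusion, the stationary rate function is known to be the quasi-potential \cite{BG04,Far09}, but no closed form is available when $d\ge2$. For asymmetric open systems in higher dimensions, the law of large numbers was proved in \cite{Bah12}. To our knowledge, no stationary LDP has been obtained for \eqref{eq:model} with $d\ge2$.

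We work directly with $N^{-d}\log\mu_N$. A time reversal, of the type used by Lebowitz and Spohn \cite{LS99}, writes $\mu_N$ as an exponential moment of the boundary currents of a second exclusion process. It follows that $N^{-d}\log\mu_N$ is uniformly Lipschitz, so that it has limit points. We bound these from above by test functions, and from below at a dense set of profiles. This scheme of compactness and identification is familiar in large deviations; see, e.g., Puhalskii \cite{Puh16}. The idea that optimal fluctuations are reversed entropy solutions comes from \cite{Bah10,BD06}. The main microscopic task is to make a reservoir inject more than its natural current, at exactly the optimal cost. We do so with the reversed clocks of an auxiliary process. The only deep result that we quote is the hydrodynamic limit of Rezakhanlou \cite{Rez91}. The low and high density phases are not treated here.

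The paper is organized as follows. Section \ref{sec:re} states the results, and Section \ref{sec:proof} proves them. Section \ref{sec:ex} gives two examples.

\section{Open Exclusion Processes in the Maximal Current Phase}

\subsection{Setting and Results}\label{sec:re}

Let $\T=(\R/\Z)^{d-1}$ and $\Omega=[0,1]\times\T$, with points $(x,y)$. Let $\M$ be the set of measurable profiles $\rho:\Omega\to[0,1]$. With the weak$^*$ topology of $L^\infty$, it is compact and metrizable. We identify a configuration $\xi$ with the profile equal to $\xi(z)$ on the cube $z/N+(-1/N,0]^d$. For $\rho\in\M$, let $\nu_\rho$ be the product Bernoulli law whose parameters are the averages of $\rho$ over these cubes. The norm of $L^1(\Omega)$ is $\|\cdot\|_1$, and relative entropy is $H(\cdot|\cdot)$. We use the functions
\begin{gather*}
f(r)=r(1-r),\qquad \ell(r)=\log\frac r{1-r},\qquad g(r)=f(r)\ell(r)-r,\\
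M(u,r)=u\log r+(1-u)\log(1-r),\qquad h(r)=M(r,r).
\end{gather*}
Note that $g'=f'h'$ and $g(1-r)=-g(r)-1$.

\begin{deff}
The family $\{\mu_N\}$ satisfies the LDP at speed $N^d$, with a lower semicontinuous rate function $\I$, if for all open $O\subset\M$ and closed $A\subset\M$,
$$
\liminf_{N\to\infty}N^{-d}\log\mu_N(O)\ge-\inf_O\I,\qquad
\limsup_{N\to\infty}N^{-d}\log\mu_N(A)\le-\inf_A\I .
$$
\end{deff}

\begin{asp}\label{asp}
We have $d\ge1$, $q\ge0$, $p-q=1$, $\gamma>0$, and $0<\rho_+<1/2<\rho_-<1$.
\end{asp}

\begin{rem}
The condition $p-q=1$ only fixes the unit of time. The totally asymmetric case $q=0$ is included, and $\gamma$ need not be small.
\end{rem}

\para{Rate function.}
For $\rho\in\M$, define
\begin{equation}\label{eq:rate}
\I(\rho)=\log4+\sup_F\int_\Omega\Big[\rho\log\big(\rho(1-F)\big)+(1-\rho)\log\big((1-\rho)F\big)\Big]dx\,dy .
\end{equation}
The supremum is over measurable $F:\Omega\to[\rho_+,\rho_-]$ that are nonincreasing in $x$. The function $\I$ is convex and lower semicontinuous on $\M$, and it is continuous in $L^1$.

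\begin{thm}\label{thm:main}
Under Assumption \ref{asp}, the family $\{\mu_N\}$ satisfies the LDP in $\M$ at speed $N^d$ with rate function $\I$.
\end{thm}

\subsubsection{Zero point and alternative representation of $\I$}

Taking $F=1/2$ gives $\I(\rho)\ge\int(h(\rho)+\log2)$. Also $\I(1/2)=0$, so the constant $1/2$ is the only zero of $\I$.

For $u:[0,1]\to[0,1]$, let $\hat u$ be the derivative of the least concave majorant of $x\mapsto\int_0^xu$. Integration by parts gives
\begin{equation}\label{eq:hull}
\int_0^1u\lambda\le\int_0^1\hat u\lambda\quad\text{for bounded nonincreasing }\lambda .
\end{equation}
Equality holds if $\lambda$ is a function of $\hat u$. Indeed, $u=\hat u$ a.e.\ on the contact set, and on each complementary interval $\hat u$ is the average of $u$.

The integrand in \eqref{eq:rate} is $h(\rho)+M(u,F)$ with $u=1-\rho$, and $M(u,F)=u\ell(F)+\log(1-F)$. By \eqref{eq:hull}, the supremum is attained by taking, on each line, $F=(\hat u\vee\rho_+)\wedge\rho_-$. This yields the following form of the result.

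\begin{cor}
The rate function in Theorem \ref{thm:main} is $\I(\rho)=\int_\T\I_1(\rho(\cdot,y))\,dy$, where $\I_1$ is \eqref{eq:rate} for $d=1$, the functional of \cite{DLS03}.
\end{cor}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We multiply all rates by $N$, which does not change $\mu_N$. The letter $C$ denotes constants independent of $N$, and $o(1)$ refers to $N\to\infty$. We often use the entropy inequality $\E_\Q X\le H(\Q|\PP)+\log\E_\PP e^X$.

Let $\PP^{u,v}$ be the law of the process \eqref{eq:model} with left density $u$ and right density $v$. The \emph{mirror process} with densities $(u,v)$ is obtained by interchanging $p$ and $q$. We realize these processes with one Poisson clock for each directed bond and each reservoir move. When a clock rings, its move is made if it is allowed. Configurations driven by the same clocks keep their order.

Set $a=\rho_+$ and $b=\rho_-$, so that $a<1/2<b$. The reflection $z_1\mapsto N+1-z_1$ sends $\mu_N$ to the invariant law $\psi_N$ of the mirror process with densities $(a,b)$. Let $\mathcal R$ be the set of measurable $r:\Omega\to[1-b,1-a]$ that are nonincreasing in $x$, and let $W(\rho,r)=\int_\Omega M(\rho,r)$. We must prove the LDP for $\psi_N$ with rate function
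\begin{equation}\label{eq:rate2}
\tilde\I(\rho)=\log4+\int_\Omega h(\rho)+\sup_{r\in\mathcal R}W(\rho,r).
\end{equation}
Define
$$
U_N(\xi)=N^{-d}\log\psi_N(\xi),\qquad U_N(\rho)=\int U_N\,d\nu_\rho .
$$
The two definitions agree on configurations.

\subsubsection{A Road Map of the Proof}

{\bf Step 1:} Section \ref{sec:rev} represents $\psi_N$ by the process $\PP^{a,b}$ and shows that $U_N$ is Lipschitz.

{\bf Step 2:} Section \ref{sec:loc} proves local equilibrium for all path laws with relative entropy $O(N^d)$.

{\bf Step 3:} Section \ref{sec:up} bounds the cost of large boundary currents. It then shows that $U_N(\xi)\le-\log4-W(\xi,r)+o(1)$ for every $r\in\mathcal R$.

{\bf Step 4:} Section \ref{sec:low} constructs path laws that attain this cost. It obtains the reverse bound for the limit points of $U_N$, on a dense set of profiles. Section \ref{sec:end} deduces the LDP.

\subsubsection{Time Reversal and Compactness}\label{sec:rev}

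For a function $G(s,x,y)$, let $N^dJ^-_t(G)$ be the sum of $G(s,0,k/N)$ over the creations at sites $(1,k)$ and times $s\le t$, minus the same sum over the removals. Define $J^+_t(G)$ likewise at $x=1$, with removals counted positively. Thus $J^-_t=J^-_t(1)$ is the net inflow and $J^+_t=J^+_t(1)$ is the net outflow. Set
$$
R^{u,v}_t=-\ell(u)J_t^-+\ell(v)J_t^+-(v-u)t,\qquad R_t=R_t^{a,b}.
$$

\begin{lm}\label{lm:rev}
Let $u,v\in(0,1)$, and consider a path from $\xi$ to $\xi'$ on $[0,t]$. The density of its time reversal, under the mirror process with densities $(u,v)$ started from $\xi'$, is $\exp(N^dR^{u,v}_t)$ times its density under $\PP^{u,v}_\xi$. Consequently,
\begin{equation}\label{eq:FK}
\psi_N(\xi)=\E^{a,b}_\xi\big[e^{N^dR_t}\psi_N(\xi_t)\big].
\end{equation}
Moreover,
\begin{equation}\label{eq:lip}
\ell(a)\|\rho-\rho'\|_1\le U_N(\rho)-U_N(\rho')\le\ell(b)\|\rho-\rho'\|_1\quad\text{whenever }\rho'\le\rho .
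\end{equation}
\end{lm}

\begin{proof}
A bulk jump has the same rate as its reversal in the mirror process. For a creation on the left, the ratio of the rates is $p(1-u)/(pu)=e^{-\ell(u)}$. The other reservoir moves are similar.

It remains to compare the total jump rates. Consider one line, and let $\xi^-$ and $\xi^+$ be the values at its ends. Up to the factor $N$, the original rate minus the mirror rate is $\xi^--\xi^+$ in the bulk, $u-\xi^-$ on the left, and $\xi^+-v$ on the right. The sum is $u-v$. This proves the first claim, and \eqref{eq:FK} follows from the invariance of $\psi_N$.

The first claim also shows that $2^{-N^d}\E^{a,b}_\xi e^{N^dR_t}$ is the probability of $\xi$ at time $t$ for the mirror process started from the uniform law. It therefore tends to $\psi_N(\xi)$ as $t\to\infty$. Add one particle to $\xi$ and use the same clocks. The discrepancy either survives, or disappears on the left, or disappears on the right. Accordingly, $N^dR_t$ changes by $0$, $\ell(a)$, or $\ell(b)$. Since $\ell(a)<0<\ell(b)$, we obtain \eqref{eq:lip} for configurations. A monotone coupling extends it to profiles.
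\end{proof}

Since $\max U_N\in[-\log2,0]$, the functions $U_N$ are uniformly bounded and uniformly Lipschitz on $(\M,\|\cdot\|_1)$. This space is separable. Hence every subsequence has a further subsequence along which $U_N$ converges pointwise. We call such a limit $U$ a \emph{limit point}. It satisfies \eqref{eq:lip}.

\subsubsection{Local Equilibrium}\label{sec:loc}

The results of this subsection hold, with the same proofs, for any reservoir densities in $[0,1]$ and for cylinders of any fixed macroscopic length. By reflection, they also apply to the mirror process.

Fix $T$. Path laws $\Q=\Q_N$ on $[0,T]$ are called \emph{admissible} if $H(\Q|\PP)\le CN^d$, where $\PP$ is the exclusion process with the same initial law. Under $\PP$, the number $\mathcal N$ of reservoir moves is dominated by a Poisson variable of mean $O(N^d)$. Hence
\begin{equation}\label{eq:count}
\lambda\,\E_\Q\mathcal N\le H(\Q|\PP)+C_{\lambda,T}N^d\qquad(\lambda>0).
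\end{equation}
Tile $\Lambda_N$ by cubes $B$ of side $K=\lfloor\log N\rfloor$, leaving out $O(KN^{d-1})$ sites. Let $\bar\xi$ be the profile obtained by averaging $\xi$ over each cube.

The first part of the next lemma is a one-block estimate in the sense of \cite{GPV}. The second part is related to \cite{Kos01}, and it uses a sequential coupling as in \cite{Mar96}.

\begin{lm}\label{lm:loc}
Let $\Q$ be admissible.

{\rm(a)} For smooth $G$, uniformly in $t\le T$,
$$
\E_\Q\!\int_\Omega(\xi_tG_t-\xi_0G_0)=\E_\Q\Big[J^-_t(G)-J^+_t(G)+\int_0^t\!\!\int_\Omega\big(\bar\xi_s\,\partial_sG+f(\bar\xi_s)\,\partial_xG\big)\Big]+o(1).
$$

{\rm(b)} If $s\mapsto\rho_s\in\M$ is continuous in $L^1$ and $S\subset[0,T]$ is an interval, then
$$
\int_S\big|\E_\Q U_N(\xi_s)-U_N(\rho_s)\big|\,ds\le C\int_S\E_\Q\|\bar\xi_s-\rho_s\|_1\,ds+o(1),
$$
where $C$ depends only on $a$ and $b$.

The errors are uniform over laws with a given entropy bound.
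\end{lm}

\begin{proof}
Let $m_s$ be the law of $\xi_s$ under $\Q$. Let $\mathcal L$ be the generator, with rates $Nc(\xi,\xi')$. Apply the entropy inequality to the exponential martingale associated with $w_s=(m_s+\kappa)^{1/2}$. This gives
$$
H(\Q|\PP)\ge\E_\Q\Big[\log\frac{w_T(\xi_T)}{w_0(\xi_0)}-\int_0^T\frac{\partial_sw_s+\mathcal Lw_s}{w_s}(\xi_s)\,ds\Big].
$$
As $\kappa\to0$, the term with $\partial_sw_s$ vanishes, and we obtain
$$
H(\Q|\PP)\ge-\tfrac12N^d\log2+N\int_0^T\sum_{\xi,\xi'}c(\xi,\xi')\Big(m_s(\xi)-\sqrt{m_s(\xi)m_s(\xi')}\Big)ds .
$$
The reservoir moves contribute at least $-CN^{d-1}$ to the sum. For the bulk moves, write $m-\sqrt{mm'}=\frac12(\sqrt m-\sqrt{m'})^2+\frac12(m-m')$. The second part telescopes along each line and contributes $O(N^{d-1})$. Therefore
$$
\int_0^T\D(m_s)\,ds\le CN^{d-1},\qquad
\D(m)=\sum_{e}\sum_\xi\big(\sqrt{m(\xi^e)}-\sqrt{m(\xi)}\big)^2,
$$
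where $\xi^e$ is $\xi$ with the values at the ends of the bond $e$ exchanged.

Let $m^B$ be the average of $m$ over the permutations of the sites of $B$. Each permutation is a product of at most $K^{2d}$ exchanges along bonds of $B$. The Cauchy--Schwarz inequality then yields
\begin{equation}\label{eq:exch}
\int_0^T(K/N)^d\sum_B\|m_s-m_s^B\|_{\rm TV}\,ds\le CK^{5d/2}N^{-1/2}=o(1).
\end{equation}

(a) The reservoir moves change $\int\xi_sG_s$ by $J_t^-(G)-J_t^+(G)+O(\mathcal N/N^{d+1})$. Let $X_t$ be the change due to bulk jumps, and let $\tilde X_t$ be its compensator under $\PP$. The jumps have size $O(N^{-d-1})$ and total rate $O(N^{d+1})$. Thus
$$
\log\E_\PP\exp\big(\pm N^{d+1/2}(X_t-\tilde X_t)\big)\le CN^d,
$$
and $\E_\Q(X_t-\tilde X_t)=o(1)$. By symmetry, the transverse bonds contribute $O(1/N)$ to $\tilde X_t$. The rest is the time integral of a Riemann sum of $\partial_xG$ against
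$$
p\,\xi(z)(1-\xi(z+e_1))-q\,\xi(z+e_1)(1-\xi(z)).
$$
For a bond inside $B$, the mean of this quantity under $m_s^B$, given $\bar\xi$, is $f(\bar\xi)+O(K^{-d})$. Now use \eqref{eq:exch}.

(b) We couple $\xi\sim m_s$ with a configuration $\eta$, one cube at a time. Draw $\xi|_B$ from its law given the values of $\xi$ in the earlier cubes. On average, this law is within $\|m_s-m_s^B\|_{\rm TV}$ of its symmetrization. Draw $\eta|_B$, whatever the past, as a Bernoulli configuration whose density is the average of $\rho_s$ on $B$. Two exchangeable configurations can be coupled so that one contains the other. Their Hamming distance is then the difference of their particle numbers. Hence
$$
\E\|\xi-\eta\|_1\le\E\|\bar\xi-\rho_s\|_1+(K/N)^d\sum_B\|m_s-m_s^B\|_{\rm TV}+o(1).
$$
The law of $\eta$ is a product law whose profile is within $o(1)$ of $\rho_s$ in $L^1$. The claim follows from \eqref{eq:lip} and \eqref{eq:exch}.
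\end{proof}

\begin{cor}\label{cor:dual}
Let $r(s,x,y)\in(0,1)$ be smooth, with $\partial_sr+\partial_xf(r)=0$ and $\partial_xr\le0$. For admissible $\Q$, uniformly in $t\le T$,
$$
\E_\Q\big[W(\xi_t,r_t)-W(\xi_0,r_0)\big]\ge\E_\Q\big[J^-_t(\ell(r))-J^+_t(\ell(r))\big]+\int_0^t\!\!\int_\Omega\partial_xr-o(1).
$$
\end{cor}

\begin{proof}
Use Lemma \ref{lm:loc}(a) with $G=\ell(r)$. For every $u\in[0,1]$,
$$
u\,\partial_sG+f(u)\,\partial_xG+\partial_s\log(1-r)=\partial_xr-(u-r)^2\partial_xG\ge\partial_xr .\qedhere
$$
\end{proof}

Smooth nonincreasing initial data on $\R$ give such solutions for all $s\ge0$, because the characteristics $x+s(1-2r_0(x))$ spread apart.

\subsubsection{Upper Bound for the Stationary Weights}\label{sec:up}

In this subsection $\PP=\PP^{a,b}$, and $H_t$ is the relative entropy of $\Q$ with respect to $\PP$ on $[0,t]$.

\begin{lm}\label{lm:bdry}
Let $F^-:[0,T]\times\T\to[a,1/2]$ and $F^+:[0,T]\times\T\to[1/2,b]$ be smooth. For admissible $\Q$, uniformly in $t\le T$,
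$$
\E_\Q\big[J^-_t(\ell(F^-)-\ell(a))+J^+_t(\ell(b)-\ell(F^+))\big]\le\frac{H_t}{N^d}+\int_0^t\!\!\int_\T(F^--a+b-F^+)+o(1).
$$
\end{lm}

\begin{proof}
Put $\theta^-=\ell(F^-)-\ell(a)\ge0$ and $\theta^+=\ell(b)-\ell(F^+)\ge0$. By \eqref{eq:count}, we may approximate $F^\pm$ by step functions of time. By the entropy inequality and the Markov property, it then suffices to take $F^\pm$ independent of time and to show, uniformly in $\xi$ and $\tau\le1/4$, that
\begin{equation}\label{eq:mgf}
N^{-d}\log\E_\xi\exp\big(N^d[J^-_\tau(\theta^-)+J^+_\tau(\theta^+)]\big)\le\tau\int_\T(F^--a+b-F^+)+o(1).
\end{equation}

Let $\zeta$ be the process on the first $\lfloor N/3\rfloor$ layers, with densities $(a,0)$ and empty initial state. Drive it by the clocks of $\xi$, using the outgoing bonds of its last layer for removals. Then $\zeta_s\le\xi_s$. At the left boundary, each creation in $\xi$ is a creation in $\zeta$, and each removal in $\zeta$ is a removal in $\xi$. So $J^-_\tau(\theta^-)$ can only increase when $\xi$ is replaced by $\zeta$.

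Reflection combined with the exchange of particles and holes gives a similar bound for $J^+_\tau(\theta^+)$, by a process on the last third. The two auxiliary processes are independent. It is thus enough to treat $\zeta$.

Let $\PP'$ be the law of $\zeta$, and let $d\Q'=Z^{-1}\exp(N^dJ^-_\tau(\theta^-))\,d\PP'$. By Jensen's inequality and \eqref{eq:count}, $\Q'$ is admissible. Fix $\kappa<1/20$. Let $r$ be as in Corollary \ref{cor:dual}, with $r_0=F^-(y)$ for $x\le0$ and $r_0=a$ for $x\ge\kappa$. Since $F^-\le1/2$, up to time $1/4$ we have $r=F^-$ at the left end and $r=a$ at the right end of the short cylinder.

On that cylinder, conservation of mass gives $W(\zeta_\tau,a)-W(0,a)=\ell(a)(J^-_\tau-J^+_\tau)$. Subtracting this from the inequality of Corollary \ref{cor:dual}, we get
$$
\E_{\Q'}J^-_\tau(\theta^-)\le\tau\int_\T(F^--a)+\E_{\Q'}\Phi(\zeta_\tau)+C\kappa+o(1),\qquad\Phi(\zeta)=W(\zeta,r_\tau)-W(\zeta,a).
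$$
The function $\Phi$ is increasing. Jensen's inequality on each lattice cube gives $\int e^{N^d\Phi}d\nu_a\le1$. Under $\PP'$, the law of $\zeta_\tau$ is dominated by $\nu_a$, which is invariant for the densities $(a,a)$. Hence $N^d\E_{\Q'}\Phi(\zeta_\tau)\le H(\Q'|\PP')$. Since $\log Z=N^d\E_{\Q'}J_\tau^-(\theta^-)-H(\Q'|\PP')$ and $\kappa$ is arbitrary, \eqref{eq:mgf} follows.
\end{proof}

\begin{prop}\label{prop:up}
We have $U_N(1/2)\to-\log2$. For each $r\in\mathcal R$, uniformly in $\xi$,
$$
U_N(\xi)\le-\log4-W(\xi,r)+o(1).
$$
\end{prop}

\begin{proof}
Fix $\xi$ and a large $T$. By \eqref{eq:FK}, $\exp(N^d[R_t+U_N(\xi_t)-U_N(\xi)])$ is a martingale of mean one under $\PP_\xi$. Let $\Q$ be the law that it defines. Then
$$
N^{-d}H_t=\E_\Q[R_t+U_N(\xi_t)]-U_N(\xi).
$$
Together with \eqref{eq:count}, this shows that $\Q$ is admissible, uniformly in $\xi$. Lemma \ref{lm:bdry} now gives
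\begin{equation}\label{eq:key}
U_N(\xi)\le\E_\Q\big[U_N(\xi_t)+J^+_t(\ell(F^+))-J^-_t(\ell(F^-))\big]-\int_0^t\!\!\int_\T(F^+-F^-)+o(1).
\end{equation}
We use this inequality twice. The constants below do not depend on $T$.

First take $t=T$ and $F^\pm=\frac12\pm\kappa$, with $\kappa=T^{-1/3}$. Since $U_N$ is bounded and $\ell(\frac12+\kappa)=4\kappa+O(\kappa^3)$, we find
$$
\E_\Q(J^-_T+J^+_T)\ge T/2-CT^{2/3}-o(1).
$$
Lemma \ref{lm:loc}(a) with $G=x-\frac12$ turns this into $\E_\Q\int_0^T\!\int_\Omega f(\bar\xi_s)\ge T/4-CT^{2/3}-o(1)$. As $f(u)=\frac14-(u-\frac12)^2$, it follows that
$$
\int_0^T\E_\Q\|\bar\xi_s-\tfrac12\|_1\,ds\le CT^{5/6}+o(1).
$$
By Lemma \ref{lm:loc}(b), there is $t\in[T/2,T]$, depending on $N$ and $\xi$, such that
\begin{equation}\label{eq:relax}
\E_\Q U_N(\xi_t)\le U_N(1/2)+CT^{-1/6}+o(1).
\end{equation}

Next let $r_0$ be smooth and nonincreasing in $x$, equal to $1-a$ for $x\le0$ and to $1-b$ for $x\ge1$. Let $r_s$ be the corresponding solution. The relation $r=r_0(x-s(1-2r),y)$ shows that
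$$
r(s,0,y)\ge\tfrac12\ge r(s,1,y),\qquad|1-2r_s|\le1/s\ \text{ on }\Omega .
$$
We may therefore take $F^-=1-r(s,0,y)$ and $F^+=1-r(s,1,y)$ in \eqref{eq:key}. Corollary \ref{cor:dual} gives
$$
U_N(\xi)+W(\xi,r_0)\le\E_\Q\big[U_N(\xi_t)+W(\xi_t,r_t)\big]+o(1).
$$
Choose $t$ as in \eqref{eq:relax}. Then $W(\xi_t,r_t)=-\log2+O(1/T)$. Let $N\to\infty$ and then $T\to\infty$. The functions $r_0$ are dense in $\mathcal R$ for the $L^1$ norm. So for all $r\in\mathcal R$,
$$
\max_\xi\big[U_N(\xi)+W(\xi,r)\big]\le U_N(1/2)-\log2+o(1).
$$
With $r=1/2$, this reads $\max U_N\le U_N(1/2)+o(1)$. But $\max U_N\ge-\log2$, and $U_N(1/2)\le-\log2$ by Jensen's inequality. Both claims follow.
\end{proof}

\subsubsection{Lower Bound for the Limit Points}\label{sec:low}

Fix a limit point $U$ and work along its subsequence. Divide $\T$ into $n^{d-1}$ equal cubes, called \emph{cells}. A profile is \emph{cellular} if it does not depend on $y$ within each cell. By a \emph{solution} we mean an entropy solution of $\partial_t\rho+\partial_xf(\rho)=0$ for $x\in\R$, taken cell by cell.

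We recall two facts. The first is the finite speed of propagation. Suppose the bulk clocks are contained in independent Poisson clocks of twice the usual rates. By counting paths, there is $c\in(0,1/8]$ with the following property. For each $\delta>0$, with probability $1-o(1)$, no chain of successive rings in $[0,c\delta]$ links two sites at distance $\delta N/8$ or more.

The second is the theorem of Rezakhanlou \cite{Rez91}. Consider an irreducible finite range exclusion process on $\Z^d$ with mean drift $\mathsf v$, sped up by $N$ and started from a product law with a measurable profile. At each time, its empirical density converges weakly in probability to the entropy solution of $\partial_t\rho+\mathsf v\cdot\nabla f(\rho)=0$. Here $\mathsf v=e_1$. By the first fact, the theorem also holds for short times on the cylinder, away from its ends.

\begin{lm}\label{lm:block}
Let $\delta$ be small. Let $\rho$ be a cellular solution with $\rho_0=F^-(y)\in[a,1/2]$ for $x\le\delta$ and $\rho_0=F^+(y)\in[1/2,b]$ for $x\ge1-\delta$. Then, for $0<t\le c\delta$,
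$$
U(\rho_0)\ge U(\rho_t)+t\int_\T\big(g(F^+)-g(F^-)\big)-Cn\delta^2,
$$
where $C$ depends only on $d,p,\gamma,a,b$.
\end{lm}

\begin{proof}
By \emph{data} we mean the initial configuration together with the clocks on $[0,t]$.

\para{Step (i): A reversed boundary layer.}
Fix a constant $F\in[a,1/2]$, and put $\theta=\ell(F)-\ell(a)$. Let $\PP_F$ be the law of the data of the process $\zeta$ with densities $(a,F)$ and initial law $\nu_F$. Define
$$
d\Q_F=\exp\big(N^d[\theta J_t^--(F-a)t]\big)\,d\PP_F .
$$
We have $\nu_F(\zeta_t)/\nu_F(\zeta_0)=\exp(N^d\ell(F)[J^-_t-J^+_t])$. Hence Lemma \ref{lm:rev} shows that $\Q_F$ is a probability, and that under $\Q_F$ the path $\check\zeta_s=\zeta_{t-s}$ is the mirror process with densities $(a,F)$ started from $\nu_F$. Couple $\check\zeta$ below the stationary mirror process with densities $(F,F)$. We claim three properties.

First, the two processes are within $o(1)$ in mean $L^1$ distance at each time, and
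\begin{equation}\label{eq:cost}
\E_{\Q_F}J_t^-=tf(F)+o(1),\qquad N^{-d}H(\Q_F|\PP_F)=t\big[\theta f(F)-(F-a)\big]+o(1).
\end{equation}
To see this, let $i_s$ be the normalized mean inflow of $\check\zeta$ at the right end. By the coupling, $i_s\ge sf(F)$. The block averages of $\check\zeta$ have mean at most $F\le1/2$, so by concavity their mean flux is at most $f(F)$. Lemma \ref{lm:loc}(a) for the mirror process, with $G=x$, gives
$$
0\ge\E\int_\Omega x(\check\zeta_s-F)\ge i_s-sf(F)-o(1).
$$
So $i_s=sf(F)+o(1)$, and the missing mass is $o(1)$. Conservation of mass gives \eqref{eq:cost}.

Second, under $\Q_F$ the bulk clocks are contained in Poisson clocks of twice the usual rates, and the reservoir clocks in Poisson clocks of rate $O(N)$. Indeed, the density of $\Q_F$ depends only on the path. Given the path, the rings that have no effect are therefore Poisson on the times at which their move is blocked. The remaining rings are reversed rings of the clocks of $\check\zeta$.

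Third, the laws under $\Q_F$ and $\PP_F$ of the data in $\{\delta/4\le x\le\delta\}$ are within $o(1)$ in total variation. Indeed, discrepancies between the two mirror processes arise only at $x=0$, and with probability $1-o(1)$ they stay in $\{x\le\delta/8\}$. By Lemma \ref{lm:rev}, the reversal of the stationary mirror process is the stationary process $\PP^{F,F}$. Finally, the bulk data are recovered from the path by the same local rule in both cases, namely by adding the ineffective rings.

\para{Step (ii): Patching.}
Assign each directed bond to its starting site. Over each cell, take a box with $\lfloor\delta N\rfloor$ layers and transverse side $\lfloor N/n\rfloor$, adjacent to $x=0$. In this box use the data of an independent sample of $\Q_F$, with $F$ the value of $F^-$ on the cell. Do the same at $x=1$ with $F^+$, after reflecting and exchanging particles and holes. Elsewhere use $\nu_{\rho_0}$ and ordinary clocks. Let $\Q$ be the resulting law of the data. Let $\xi$ be the process that these data drive, with densities $(a,b)$.

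Let $H$ be the entropy of $\Q$ relative to $\nu_{\rho_0}$ with ordinary clocks. Entropy relative to a product law is superadditive, and $\Q_F$ is invariant under transverse translations. So one box costs at most $n^{1-d}H(\Q_F|\PP_F)$. By \eqref{eq:cost},
\begin{equation}\label{eq:H}
\frac H{N^d}\le t\int_\T\Big[(\ell(F^-)-\ell(a))f(F^-)+(\ell(b)-\ell(F^+))f(F^+)-(F^--a+b-F^+)\Big]+o(1).
\end{equation}
In particular, the law of $\xi$ is admissible. The first property and \eqref{eq:lip} give $\E_\Q U_N(\xi_0)=U(\rho_0)+o(1)$. Apply the entropy inequality to \eqref{eq:FK}, conditionally on $\xi_0$. For every $s\le t$, we obtain
\begin{equation}\label{eq:jensen}
U(\rho_0)\ge\E_\Q\big[U_N(\xi_s)+R_s\big]-N^{-d}H-o(1).
\end{equation}

\para{Step (iii): The behavior of $\xi$.}
Let $A_1$ be the set of points within $3\delta/4$ of an end of $\Omega$ and farther than $\delta/4$ from the walls of the cells. Let $A_2=\{\delta/2\le x\le1-\delta/2\}$. The rest of $\Omega$ has volume at most $Cn\delta^2$.

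By the second property, with probability $1-o(1)$ the process $\xi$ agrees on $A_1$ with the auxiliary process of its box. Thus $\int_0^t\E_\Q\int_{A_1}|\bar\xi_s-\rho_s|\,ds=o(1)$. The boundary sites near the walls form a fraction $O(n\delta)$ of all boundary sites. So \eqref{eq:cost} and translation invariance give
\begin{equation}\label{eq:R}
\E_\Q R_t\ge t\int_\T\big[-\ell(a)f(F^-)+\ell(b)f(F^+)-(b-a)\big]-Cn\delta^2-o(1).
\end{equation}

Let $\eta$ be an ordinary exclusion process on $[-4,4]\times\T$, with empty reservoirs and initial profile $\rho_0\mathbf 1_{|x|\le2}$. By the second and third properties, $\xi$ and $\eta$ can be coupled to agree on $A_2$ with probability $1-o(1)$. By \cite{Rez91}, $\E\bar\eta$ converges weakly to a solution $\rho'$ that equals $\rho$ on $\Omega$.

Let $j$ be a weak limit of $\E f(\bar\eta)$. By Lemma \ref{lm:loc}(a), $\partial_s\rho'+\partial_xj=0$, so $j-f(\rho')$ does not depend on $x$. Both terms vanish for $x>3$, and hence $j=f(\rho')$. The identity $f(u)=f(\rho')+f'(\rho')(u-\rho')-(u-\rho')^2$ now shows that $\E\iint(\bar\eta-\rho')^2\to0$. Thus $\int_0^t\E_\Q\int_{A_2}|\bar\xi_s-\rho_s|\,ds=o(1)$.

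Average \eqref{eq:jensen} over $s\in[t-\tau,t]$. Use Lemma \ref{lm:loc}(b), \eqref{eq:H}, \eqref{eq:R}, and $\E_\Q|R_t-R_s|\le C\tau$. Letting $N\to\infty$ and then $\tau\to0$ proves the lemma.
\end{proof}

\begin{cor}\label{cor:path}
Let $u$ be a cellular solution on $[0,T]$ that is Lipschitz in $(t,x)$ near $x=0$ and $x=1$. Assume $u(t,0,y)\in[a,1/2]$ and $u(t,1,y)\in[1/2,b]$. Then
$$
U(u_0)\ge U(u_T)+\int_0^T\!\!\int_\T\big[g(u(t,1,y))-g(u(t,0,y))\big]dy\,dt .
$$
\end{cor}

\begin{proof}
Cut $[0,T]$ into $O(1/\delta)$ steps of length at most $c\delta$. At the start $s$ of a step, replace $u_s$ by $u(s,0,y)$ for $x\le\delta$ and by $u(s,1,y)$ for $x\ge1-\delta$. This changes it by $O(\delta^2)$ in $L^1([-\delta,1+\delta]\times\T)$. By the local $L^1$ contraction, the change on $\Omega$ at the end of the step is also $O(\delta^2)$. By Lemma \ref{lm:block} and \eqref{eq:lip}, each step satisfies the desired inequality up to $O(\delta^2)$. Sum over the steps and let $\delta\to0$.
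\end{proof}

\begin{prop}\label{prop:low}
For every cellular $\rho\in\M$, there is $r^*\in\mathcal R$ such that
$$
U(\rho)\ge-\log4-W(\rho,r^*).
$$
\end{prop}

\begin{proof}
All constructions are made cell by cell. We suppress $y$ and the integration over $y$. Let $r^*=(\hat\rho\vee(1-b))\wedge(1-a)$.

\para{Step (i): Removing the truncation.}
Let $(0,x_1)$ and $(x_2,1)$ be the intervals, possibly empty, on which $\hat\rho>1-a$ and $\hat\rho<1-b$. The primitive of $\rho$ touches its concave majorant at $x_1$ and $x_2$. Put
$$
\kappa_1=\int_0^{x_1}\big(\rho-(1-a)\big)\ge0,\qquad\kappa_2=\int_{x_2}^1\big((1-b)-\rho\big)\ge0 .
$$
Obtain $\rho'$ from $\rho$ by removing the leftmost mass $\kappa_1$ and filling the rightmost holes of mass $\kappa_2$. By \eqref{eq:lip},
$$
U(\rho)\ge U(\rho')+\ell(a)\kappa_1-\ell(b)\kappa_2,\quad\text{while}\quad W(\rho,r^*)=W(\rho',r^*)-\ell(a)\kappa_1+\ell(b)\kappa_2 .
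$$
For $x\le x_1$, we have $\int_x^{x_1}\rho\ge(1-a)(x_1-x)$. Hence
$$
\int_0^x\rho'=\Big(\int_0^x\rho-\kappa_1\Big)^+\le(1-a)x,
$$
with equality at $x_1$. A symmetric statement holds on $[x_2,1]$. It follows that $\widehat{\rho'}=r^*$. The equality case of \eqref{eq:hull} gives $W(\rho',r^*)=\int h(r^*)$. It is therefore enough to prove
\begin{equation}\label{eq:goal}
U(\rho')\ge-\log4-\int_0^1h(r^*).
\end{equation}

\para{Step (ii): Reflecting a rarefaction wave.}
Fix a small $\varepsilon>0$. Define $v_0$ and $r_0$ on $[3\varepsilon,1-3\varepsilon]$ by affinely compressing the domains of $\rho'$ and $r^*$, respectively. Extend both functions by
$$
1\text{ on }(-\infty,\varepsilon),\quad1-a\text{ on }[\varepsilon,3\varepsilon),\quad1-b\text{ on }(1-3\varepsilon,1-\varepsilon],\quad0\text{ on }(1-\varepsilon,\infty).
$$
Then $r_0$ is nonincreasing. The primitives $V_0=\int_\varepsilon^xv_0$ and $Y_0=\int_\varepsilon^xr_0$ satisfy $V_0\le Y_0$, with equality outside $[\varepsilon,1-\varepsilon]$.

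Let $V\le Y$ be the viscosity solutions of $\partial_tV+f(\partial_xV)=0$ with these initial values. They are given by the Hopf--Lax formula
\begin{equation}\label{eq:HL}
V(t,x)=\max_{|w|\le1}\big\{V_0(x-tw)-t(1-w)^2/4\big\},
\end{equation}
and their $x$-derivatives are entropy solutions. By \eqref{eq:HL}, a maximum of such functions is again one of them. The solution $r=\partial_xY$ has no shocks, and $-1/(2t)\le\partial_xr\le0$. Since $f(1-r)=f(r)$, the reflections
$$
Y^-(t,x)=Y(t,2\varepsilon-x)+x-\varepsilon,\qquad Y^+(t,x)=Y(t,2-2\varepsilon-x)+x-(1-\varepsilon)
$$
are viscosity solutions too. Define the entropy solution
$$
u=\partial_x\max(V,Y^-,Y^+).
$$

By comparison, $r$ lies above the solution issued from $\mathbf 1_{x<\varepsilon}$. That solution has mean $1/2$ on every interval centered at $\varepsilon$. Therefore
$$
(Y^--Y)(t,\varepsilon+z)=z-\int_{\varepsilon-z}^{\varepsilon+z}r(t,x)\,dx
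$$
is nonpositive for $z\ge0$ and nonnegative for $z\le0$. Likewise, $Y^+\le Y$ for $x\le1-\varepsilon$ and $Y^+\ge Y$ for $x\ge1-\varepsilon$. So the maximum equals $Y^-$ for $x\le\varepsilon$ and $Y^+$ for $x\ge1-\varepsilon$. In particular,
\begin{equation}\label{eq:trace}
u(t,0)=1-r(t,2\varepsilon),\qquad u(t,1)=1-r(t,1-2\varepsilon).
\end{equation}
At time $0$ and on $[\varepsilon,1-\varepsilon]$, we have $Y^-=0\le V_0$ and $Y^+=V_0(1-\varepsilon)-(1-\varepsilon-x)\le V_0$. Hence $u_0=v_0$ there.

Following the characteristics backward gives $r(t,2\varepsilon)\in[1/2,1-a]$ and $r(t,1-2\varepsilon)\in[1-b,1/2]$. Near these two lines, $r$ is constant for small $t$, and so it is Lipschitz up to $t=0$. Thus $u$ satisfies the hypotheses of Corollary \ref{cor:path}.

\para{Step (iii): The entropy balance.}
Since $r$ has no shocks, $\partial_th(r)+\partial_xg(r)=0$. By \eqref{eq:trace} and $g(1-r)=-g(r)-1$,
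$$
g(u(t,1))-g(u(t,0))=\frac d{dt}\int_{2\varepsilon}^{1-2\varepsilon}h(r_t).
$$
Corollary \ref{cor:path} gives
$$
U(u_0)\ge U(u_T)+\int_{2\varepsilon}^{1-2\varepsilon}\big(h(r_T)-h(r_0)\big).
$$
Both $u_0$ and $r_0$ equal $1$ for $x\le-1$ and $0$ for $x\ge2$. For $x\in[0,1]$, the maximizers in the corresponding Hopf--Lax formulas therefore satisfy $x-Tw\in[-1,2]$, and the density is $(1-w)/2$. So $u_T$ and $r_T$ tend to $1/2$ on $[0,1]$ as $T\to\infty$. By Proposition \ref{prop:up}, $U(1/2)=-\log2=h(1/2)$. Letting $T\to\infty$ and then $\varepsilon\to0$ proves \eqref{eq:goal}.
\end{proof}

\subsubsection{Completion of the Proof}\label{sec:end}

Fix $\rho\in\M$, $r\in\mathcal R$, and $\kappa>0$. By the large deviations upper bound for independent fair coins, $\rho$ has a neighborhood $O$ that contains at most $\exp(N^d[\kappa-\int h(\rho)])$ configurations for large $N$. We may shrink $O$ so that $W(\cdot,r)\ge W(\rho,r)-\kappa$ on it. By Proposition \ref{prop:up},
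$$
\limsup_{N\to\infty}N^{-d}\log\psi_N(O)\le-\log4-\int_\Omega h(\rho)-W(\rho,r)+2\kappa .
$$
Since $\M$ is compact, this gives the upper bound with the rate function \eqref{eq:rate2}.

Now let $O$ be open and let $\rho\in O$ be cellular. Take a subsequence that realizes $\liminf N^{-d}\log\psi_N(O)$, and along which $U_N$ converges to a limit point $U$. By Proposition \ref{prop:low},
$$
N^{-d}H(\nu_\rho|\psi_N)\to\int_\Omega h(\rho)-U(\rho)\le\tilde\I(\rho).
$$
The entropy inequality gives $\nu_\rho(O)\log\psi_N(O)\ge-H(\nu_\rho|\psi_N)-\log2$, and $\nu_\rho(O)\to1$. Hence $\liminf N^{-d}\log\psi_N(O)\ge-\tilde\I(\rho)$. Cellular profiles, with $n$ arbitrary, are dense for the $L^1$ norm, and $\tilde\I$ is continuous for that norm. This gives the lower bound. Reflecting back proves Theorem \ref{thm:main}. \qed

\section{Examples}\label{sec:ex}

We illustrate the theorem with two computations. Write $s(c)=h(c)+\log2$ for the rate function of independent fair coins.

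\subsection{The Total Number of Particles}

The rate function $\I$ is the sum of a local term and a nonlocal term. Restrict \eqref{eq:rate} to constant $F$ and use Jensen's inequality. This shows that, among the profiles of mass $c$, the constant profile has the least cost. The contraction principle gives the following result.

\begin{cor}
Under Assumption \ref{asp}, the mean density $N^{-d}\sum_z\xi(z)$ satisfies under $\mu_N$ the LDP at speed $N^d$, with rate function
$$
\log4+h(c)+M(1-c,F_c),\qquad F_c=\big((1-c)\vee\rho_+\big)\wedge\rho_- .
$$
In particular, the rate function equals $2s(c)$ for $1-\rho_-\le c\le1-\rho_+$.
\end{cor}

Thus, in every dimension, a small change of the density costs twice as much as it does for independent sites.

\subsection{Two Slabs of Different Densities}

Let $1/2<c\le\min(\rho_-,1-\rho_+)$. Give one half of $\Omega$ the density $c$ and the other half the density $1-c$.

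If the dense half is $\{x<1/2\}$, the optimal $F$ is $1/2$ and the cost is $s(c)$. If the dense half is $\{x>1/2\}$, the optimal $F$ is $1-\rho$ and the cost is $2s(c)$. For $d\ge2$, the halves can also lie side by side, parallel to the drift. The cost is then $2s(c)$ again, whatever the shape of the two transverse regions. The free energy is nonlocal along the drift and additive across it.

\end{document}
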